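\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\diam}{diam}

\title{Conformal dimension of hyperbolic groups as an infimum of critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kleiner's conjecture that the Ahlfors regular conformal dimension of the boundary of a hyperbolic group is the infimum of the dimensions of the visual metrics coming from its geometric actions. Cayley graphs suffice, while CAT$(-1)$ spaces do not, even for a CAT$(-1)$ group. We deduce that conformal dimension is monotone under coarse embeddings of hyperbolic groups.
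\end{abstract}

\tableofcontents

\section{Introduction}
The (Ahlfors regular) \emph{conformal dimension} of the boundary of a non-elementary hyperbolic group $\Gamma$ is
$$\Confdim(\partial\Gamma):=\inf_\rho\ \dim_H(\partial\Gamma,\rho),$$
where $\rho$ runs over the \emph{conformal gauge}, that is, over the Ahlfors regular metrics on $\partial\Gamma$ that are quasisymmetric to a visual metric. This quasi-isometry invariant goes back to Pansu \cite{Pan89}. See \cite{MT10} for a survey and \cite{BK05} for its role in Cannon's conjecture.\vspace{2mm}

\noindent Some metrics of the gauge come from actions. Let $\Gamma$ act geometrically (isometrically, properly and cocompactly) on a proper geodesic space $X$, with \emph{critical exponent}
$$h_X:=\limsup_{T\to+\infty}\frac1T\log\#\{g\in\Gamma : d(o,go)\le T\}.$$
A metric on $\partial X=\partial\Gamma$ is \emph{visual of parameter} $a>0$ if it is comparable to $e^{-a(\cdot,\cdot)_o}$. No upper bound on $a$ is imposed. Such a metric lies in the gauge and has dimension $h_X/a$. The infimum of these ratios is called the \emph{equivariant conformal dimension} in \cite{HMT20}. Kleiner conjectured that it equals the conformal dimension, see the problem list \cite{Kap07}. We prove this conjecture.

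\begin{theorem}\label{thm-main}
Let $\Gamma$ be a non-elementary hyperbolic group and let $p>\Confdim(\partial\Gamma)$. Then $\Gamma$ has a finite generating set $S$ such that the boundary of $\Cay(\Gamma,S)$ carries a visual metric of Hausdorff dimension less than $p$. In particular the equivariant conformal dimension of $\Gamma$ equals $\Confdim(\partial\Gamma)$.
\end{theorem}

The obstacle is that a metric of the gauge need not be compatible with the action: its geometry at one place and scale may be unrelated to its geometry at another. We therefore keep only a finite amount of information from it, and let the group reproduce that information at all scales.

Fix a Cayley graph of $\Gamma$. A \emph{detour} with $n\geq 1$ sides is a sequence of geodesic segments $[x_0,x_1],\ldots,[x_{n-1},x_n]$, with $x_i\in\Gamma$, such that the identity lies on some geodesic from $x_0$ to $x_n$. A subset of $\Gamma$ is an \emph{$N$-barrier} if it meets every detour with at most $N$ sides. Let $\kappa(N)$ be the least cardinality of an $N$-barrier. The generating sets of Theorem \ref{thm-main} are barriers, and their size is controlled by the following estimate.

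\begin{theorem}\label{thm-count}
Let $Q=\Confdim(\partial\Gamma)$ and suppose that the gauge contains a metric of dimension $p$. Then there is $K>0$ such that for all $N\ge1$
$$N^{Q}\le\kappa(N)\le K\cdot N^{p}.$$
In particular $Q=\lim_{N\to+\infty}\log\kappa(N)/\log N$.
\end{theorem}

The strategy resembles Cavallucci's proof of the continuity of the critical exponent under equivariant Gromov-Hausdorff convergence \cite{Cav21}, which quantifies the work of Coornaert \cite{Coo93}. There, Ahlfors regularity and shadows give an orbit count with a uniform multiplicative error $K$, so a single scale $T$ determines the exponent up to about $(\log K)/T$. We count in the same way for a metric that does not come from any action, and then build an action out of the single scale $T=\log N$.\vspace{2mm}

\noindent The two theorems allow us to compare different groups. A map between finitely generated groups is \emph{regular} \cite{BST12} if it is Lipschitz and its fibres have bounded cardinality. Coarse embeddings are regular, and so are inclusions of subgroups.

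\begin{theorem}\label{thm-monotone}
If there is a regular map $\Gamma\to\Gamma'$ between non-elementary hyperbolic groups, then $\Confdim(\partial\Gamma)\le\Confdim(\partial\Gamma')$. In particular this holds if $\Gamma$ is a subgroup of $\Gamma'$, however distorted.
\end{theorem}

Finally, the boundary of a CAT$(-1)$ space has a visual metric of parameter $1$, so one may ask whether such spaces suffice in Kleiner's conjecture when they are available. They do not.

\begin{theorem}\label{thm-gap}
There are a group $\Gamma$ acting geometrically on a \textup{CAT}$(-1)$ space and a number $\varepsilon>0$ such that $\Confdim(\partial\Gamma)=1$, while every proper isometric action of $\Gamma$ on a \textup{CAT}$(-1)$ space has critical exponent at least $1+\varepsilon$.
\end{theorem}

\noindent Let us compare these statements with the closest earlier work known to us.
\begin{itemize}
\item[-] The equality in Theorem \ref{thm-main} was known in special cases, such as uniform lattices of rank one \cite{Pan89} and of Bourdon's buildings \cite{Bou97}, where an optimal visual metric is explicit. For general groups, nearly optimal metrics are provided by the description of conformal dimension through combinatorial modulus, due to Carrasco Piaggio \cite{Car13} and to Keith and Kleiner (see also \cite{BK13}). That construction does not produce an isometric action. The passage from polygons to visual parameters is due to Bonk and Foertsch \cite{BF06}.
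\item[-] Theorem \ref{thm-monotone} is classical for quasi-isometric embeddings. For coarse embeddings Pansu \cite{Pan21} proved it with $\Confdim(\partial\Gamma)$ replaced by the critical exponent of $\ell^p$-cohomology, which can be smaller. Poincar\'e profiles give the inequality when they are known to detect the conformal dimension of the source \cite{HMT20,HMT22,HM25}. We need no assumption of this kind.
\item[-] Buyalo \cite{Buy05} studied the entropy of hyperbolic metrics on surfaces glued along geodesics. The group of Theorem \ref{thm-gap} is of a similar nature, but the bound holds for all CAT$(-1)$ spaces at once.
\item[-] A bolder conjecture in \cite{Kap07} says that the conformal dimension, when attained, is attained by a visual metric. We do not prove this.
\end{itemize}

\section{Preliminaries on hyperbolic spaces and groups}
We refer to \cite{BH99} for the basic theory. The Gromov product is $(x,y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))$, and a space is $\delta$-hyperbolic if $(x,z)_o\ge\min\{(x,y)_o,(y,z)_o\}-\delta$ for all $o,x,y,z$. The letters $C,c$ stand for positive constants that may change from line to line.

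\subsection{Visual metrics}
\begin{defin}
Let $a>0$ and $V\ge1$. A pseudometric space satisfies the \emph{chain condition} $\mathrm{C}(a,V)$ if for all $n\ge1$ and all points $o,x_0,\ldots,x_n$
\begin{equation}\label{eq-chain}
e^{-a(x_0,x_n)_o}\le V\sum_{i=1}^n e^{-a(x_{i-1},x_i)_o}.
\end{equation}
\end{defin}
The case $n=2$ shows that such a space is $\frac{\log 2V}{a}$-hyperbolic. Every CAT$(-1)$ space satisfies $\mathrm C(1,1)$, by \cite{NS16}.

\begin{lemma}\label{lem-visual}
If a proper geodesic space $X$ satisfies $\mathrm C(a,V)$, then $\partial X$ carries a visual metric of parameter $a$.
\end{lemma}
\begin{proof}
Approximating boundary points by sequences changes each Gromov product by a bounded amount. So \eqref{eq-chain} holds on $\partial X$ with some constant $V'$ independent of $n$. Let $\rho(z,z')$ be the infimum of $\sum_i e^{-a(z_{i-1},z_i)_o}$ over all finite chains in $\partial X$ from $z$ to $z'$. Then $\rho$ satisfies the triangle inequality and lies between $e^{-a(z,z')_o}/V'$ and $e^{-a(z,z')_o}$.
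\end{proof}

The hypothesis of the next lemma is the asymptotic upper curvature bound of \cite{BF06}, where the conclusion is essentially proved. We include a short argument, modelled on Frink's metrization lemma.

\begin{lemma}\label{lem-frink}
Suppose that there are $b,C>0$ such that for all $n\geq 1$ and all $o,x_0,\ldots,x_n\in X$
$$(x_0,x_n)_o\ge\min_i\,(x_{i-1},x_i)_o-\frac{\log n}{b}-C.$$
Then for every $0<a<b$ the space $X$ satisfies $\mathrm C(a,V)$ for some $V$.
\end{lemma}
\begin{proof}
Put $q(x,y)=e^{-a(x,y)_o}$. The hypothesis reads
\begin{equation}\label{eq-max}
q(x_0,x_n)\le e^{aC}n^{a/b}\max_i q(x_{i-1},x_i).
\end{equation}
Choose an integer $V$ with $e^{aC}(2V+1)^{a/b}\le V$. We prove \eqref{eq-chain} by induction on $n$, the case $n=1$ being clear. Let $s_k=\sum_{i\le k}q(x_{i-1},x_i)$, and group the indices $k=0,\ldots,n$ according to the value of $\lfloor Vs_k/s_n\rfloor$. This gives at most $V+1$ blocks of consecutive indices, with $0$ and $n$ in different blocks. If $k<l$ are the first and last index of a block, then $q(x_k,x_l)\le V(s_l-s_k)\le s_n$ by induction. Keeping only the first and last index of each block, we get a chain from $x_0$ to $x_n$ with at most $2V+1$ links, each with $q\le s_n$. By \eqref{eq-max}, $q(x_0,x_n)\le Vs_n$.
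\end{proof}

\subsection{Hyperbolic groups and their conformal gauge}\label{subsec-groups}
A compact metric space is \emph{Ahlfors regular} of dimension $p$ if it has a measure for which balls of radius $r$ have mass comparable to $r^p$, for all $r$ up to the diameter. Then $p$ is its Hausdorff dimension. A metric $\rho$ is \emph{quasisymmetric} to $\rho_0$ if there is a homeomorphism $\eta$ of $[0,+\infty)$ such that
$$\frac{\rho(z,x)}{\rho(z,y)}\le\eta\left(\frac{\rho_0(z,x)}{\rho_0(z,y)}\right)\qquad\text{whenever } y\ne z.$$
Visual metrics coming from geometric actions of the same hyperbolic group are quasisymmetric to each other, see \cite{MT10}.

\begin{prop}[\cite{Coo93}]\label{prop-coornaert}
Let a non-elementary hyperbolic group act geometrically on a proper geodesic space $X$. Then every visual metric of parameter $a$ on $\partial X$ is Ahlfors regular of dimension $h_X/a$.
\end{prop}
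\noindent This is usually stated for small $a$. The general case follows by taking a small power of the metric.\vspace{2mm}

\noindent Until the end of Section \ref{sec-monotone}, $\Gamma$ is a non-elementary hyperbolic group with a fixed finite symmetric generating set $\Sigma$, word metric $d$ and word length $|\cdot|$. Geodesics are those of $\Cay(\Gamma,\Sigma)$, regarded as sets of vertices, and $(x,y)$ means $(x,y)_1$. We fix $\delta\ge1$ so large that:
\begin{itemize}
\item[(H1)] $(x,z)\ge\min\{(x,y),(y,z)\}-\delta$ for all $x,y,z\in\Gamma\cup\partial\Gamma$;
\item[(H2)] $(x,y)\le d(1,[x,y])\le(x,y)+\delta$ for every geodesic segment $[x,y]$;
\item[(H3)] for every $g\in\Gamma$ there is a point $\zeta(g)\in\partial\Gamma$ with $(g,\zeta(g))\ge|g|-\delta$.
\end{itemize}
For (H3), take a suitable endpoint of a geodesic line through $g$. The triangle inequality also gives
\begin{equation}\label{eq-on-geodesic}
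\min\{(g,x),(g,y)\}\ge(x,y)\qquad\text{for all } g\in[x,y].
\end{equation}

We fix a visual metric $\rho_0$, of parameter $a_0$, on the boundary of $\Cay(\Gamma,\Sigma)$. By (H1) and (H3), $(\zeta(x),\zeta(y))\ge(x,y)-3\delta$ for all $x,y\in\Gamma$. Likewise $(\zeta(x),\zeta(y))\le4\delta$ if $(x,y)\le2\delta$ and $|x|,|y|>5\delta$. Hence there are $C_0,c_0>0$ such that
\begin{align}
\rho_0(\zeta(x),\zeta(y))&\le C_0e^{-a_0(x,y)}&&\text{for all }x,y\in\Gamma,\label{eq-near}\\
\rho_0(\zeta(x),\zeta(y))&\ge c_0&&\text{if }(x,y)\le2\delta\text{ and }|x|,|y|>5\delta.\label{eq-far}
\end{align}

\section{Barriers and the conformal dimension}
Here we prove Theorems \ref{thm-main} and \ref{thm-count}. Segments reduced to a point are allowed as sides, so every $N$-barrier with $N\geq 1$ contains the identity.

\subsection{From Ahlfors regular metrics to barriers}
\begin{prop}\label{prop-count}
If the gauge contains a metric $\rho$ of dimension $p$, then there is $K>0$ such that $\kappa(N)\le KN^p$ for all $N\ge1$.
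\end{prop}
\begin{proof}
Let $\mu$ be an Ahlfors regular measure for $\rho$. For $g\in\Gamma$ let $O(g)$ be the closed $\rho_0$-ball with center $\zeta(g)$ and radius $C_0e^{-a_0(|g|-\delta)}$. It plays the role of the shadow of $g$. Put $w(g)=\diam_\rho O(g)$. As $\rho_0$ is Ahlfors regular of positive dimension, $\diam_{\rho_0}O(g)$ is comparable to $e^{-a_0|g|}$.\vspace{1mm}

\noindent\textbf{Step 1.} \emph{We have $\mu(O(g))\ge c\,w(g)^p$ for all $g$.}\\
If $y\in O(g)$ and $z\notin O(g)$, then $\rho(\zeta(g),y)\le\eta(1)\rho(\zeta(g),z)$. So $O(g)$ contains the open $\rho$-ball with center $\zeta(g)$ and radius $w(g)/(2\eta(1))$.\vspace{1mm}

\noindent\textbf{Step 2.} \emph{There is $L$ such that $w(g')\le w(g)/2$ whenever $O(g)$ meets $O(g')$ and $|g'|\ge|g|+L$.}\\
Take $z\in O(g)\cap O(g')$ and $y\in O(g)$ with $\rho_0(z,y)\ge\frac12\diam_{\rho_0}O(g)$. Every $y'\in O(g')$ satisfies
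$$\rho(z,y')\le\eta(Ce^{-a_0L})\,\rho(z,y)\le\eta(Ce^{-a_0L})\,w(g).$$
For large $L$ this is at most $w(g)/4$.\vspace{1mm}

\noindent\textbf{Step 3.} \emph{We have $\#\{g: w(g)\ge r\}\le Cr^{-p}$ for all $r>0$.}\\
If $|g|=|g'|$ and $O(g)$ meets $O(g')$, then $(g,g')\ge|g|-C$ by (H1) and (H3), so $d(g,g')\le2C$. Thus a boundary point lies in boundedly many shadows of elements of a given length. By Step 2, it lies in boundedly many shadows $O(g)$ with $r\le w(g)<2r$, and the bound does not depend on $r$. By Step 1 there are at most $Cr^{-p}$ such elements $g$. Now sum over the scales $r,2r,4r,\ldots$\vspace{1mm}

\noindent\textbf{Step 4.} \emph{Construction of the barrier.}\\
By compactness there is $c_1>0$ such that $\rho_0(z,z')\ge c_0$ implies $\rho(z,z')\ge c_1$. By Step 3 the set
$$S=\{g:|g|\le5\delta\}\cup\{g:w(g)\ge c_1/N\}$$
has at most $KN^p$ elements, with $K$ independent of $N$. Consider a detour with vertices $x_0,\ldots,x_n$, where $n\le N$. If $|x_0|\le5\delta$ or $|x_n|\le5\delta$, it meets $S$. Otherwise $\rho(\zeta(x_0),\zeta(x_n))\ge c_1$ by \eqref{eq-far}, since $(x_0,x_n)=0$. By the triangle inequality for $\rho$ there is $i$ with $\rho(\zeta(x_{i-1}),\zeta(x_i))\ge c_1/N$. Let $g$ be a point of the side $[x_{i-1},x_i]$ closest to $1$. By (H2) and \eqref{eq-on-geodesic}, both $(g,x_{i-1})$ and $(g,x_i)$ are at least $|g|-\delta$. By \eqref{eq-near}, both $\zeta(x_{i-1})$ and $\zeta(x_i)$ lie in $O(g)$. Hence $w(g)\ge c_1/N$ and $g\in S$.
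\end{proof}

\subsection{From barriers to visual metrics}
The next lemma is the subdivision used in the classical proof of exponential divergence of geodesics (\cite{BH99}, Proposition III.H.1.6). It is here that the group carries one scale to all the others.

\begin{lemma}\label{lem-power}
If $S$ is an $N$-barrier, then the product set $S^k$ is an $N^k$-barrier for every $k\geq 1$.
\end{lemma}
\begin{proof}
We use induction on $k$. Divide a detour with at most $N^k$ sides into at most $N$ blocks of at most $N^{k-1}$ consecutive sides, and join the ends of each block by a geodesic. These geodesics form a detour with at most $N$ sides, so one of them contains some $s\in S$. The corresponding block, translated by $s^{-1}$, is a detour and therefore meets $S^{k-1}$. So the block meets $sS^{k-1}$.
\end{proof}

\begin{prop}\label{prop-cayley}
Let $N\ge2$ and let $S$ be a finite symmetric $N$-barrier containing $\Sigma$. For every $0<a<\log N$ the graph $X=\Cay(\Gamma,S)$ satisfies $\mathrm C(a,V)$ for some $V$. Moreover
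$$\Confdim(\partial\Gamma)\le\frac{h_X}{a}\le\frac{\log\#S}{a}.$$
\end{prop}
\begin{proof}
Write $d_S$ and $(\cdot,\cdot)^S_o$ for the distance and the Gromov product of $X$. The geodesics $[x,y]$ of $\Cay(\Gamma,\Sigma)$ are uniform quasigeodesics of the hyperbolic graph $X$. By the Morse lemma there is $C_S$ such that
$$\big|(x,y)_o^S-d_S(o,[x,y])\big|\le C_S\qquad\text{for all }o,x,y\in\Gamma.$$
Let $o,x_0,\ldots,x_n\in\Gamma$ and $k=\lfloor\log n/\log N\rfloor+1$. Let $y$ be a point of $[x_0,x_n]$ closest to $o$ for $d_S$. By Lemma \ref{lem-power}, applied after translating by $y^{-1}$, some segment $[x_{i-1},x_i]$ meets $yS^k$. Therefore
$$(x_{i-1},x_i)^S_o\le d_S(o,y)+k+C_S\le(x_0,x_n)_o^S+\frac{\log n}{\log N}+2C_S+1.$$
With a larger additive constant this holds for arbitrary points of $X$. Lemma \ref{lem-frink} now gives the chain condition. The first inequality of the statement follows from Lemma \ref{lem-visual} and Proposition \ref{prop-coornaert}. The second holds because the ball of radius $T\in\mathbb N$ for $d_S$ is $S^T$.
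\end{proof}

Note that $C_S$ may be very large. It affects $V$, but not the range of $a$.

\begin{cor}\label{cor-cayley}
For every $p>\Confdim(\partial\Gamma)$ there is a locally finite Cayley graph $X$ of $\Gamma$ that satisfies a chain condition $\mathrm C(a,V)$ with $h_X/a<p$.
\end{cor}
\begin{proof}
The gauge contains a metric of dimension $p'<p$. By Proposition \ref{prop-count}, for every $N$ there is a symmetric $N$-barrier $S\supseteq\Sigma$ with $\#S\le2KN^{p'}+\#\Sigma$. For large $N$ we have $\log\#S<p\log N$. Apply Proposition \ref{prop-cayley} with $a$ close to $\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Combine Corollary \ref{cor-cayley}, Lemma \ref{lem-visual} and Proposition \ref{prop-coornaert}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-count}]
The upper bound is Proposition \ref{prop-count}. The lower bound is clear for $N=1$. For $N\ge2$ let $S$ be an $N$-barrier with $\kappa(N)$ elements. By Lemma \ref{lem-power}, the set $S^k\cup(S^k)^{-1}\cup\Sigma$ is a symmetric $N^k$-barrier. Proposition \ref{prop-cayley} gives
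$$Q\le\frac{\log(2\kappa(N)^k+\#\Sigma)}{k\log N}.$$
Letting $k\to+\infty$ we get $\kappa(N)\ge N^Q$. The limit formula follows because $p$ can be taken arbitrarily close to $Q$.
\end{proof}

\section{Monotonicity of the conformal dimension}\label{sec-monotone}
A regular map need not extend to the boundaries, so we cannot pull back a metric. Instead we pull back the terms of the Poincar\'e series of a Cayley graph given by Corollary \ref{cor-cayley}, and use them as weights to build barriers.

\subsection{Weights on annuli}
Put $A_n=\{g\in\Gamma:n-\delta\le|g|\le n+\delta\}$. A \emph{crossing} of $A_n$ is a sequence $g_1,\ldots,g_m\in A_n$ with $d(g_i,g_{i+1})\le6\delta$ for all $i$ and $(g_1,g_m)\le2\delta$. The following is a version of the modulus criterion of \cite{Car13}. Barriers give a direct proof.

\begin{lemma}\label{lem-weights}
Let $p>0$ and $n>4\delta$. Suppose that $\omega\colon A_n\to[0,+\infty)$ satisfies $\sum_i\omega(g_i)\ge1$ for every crossing, and that $\theta:=\sum_{g\in A_n}\omega(g)^p<1$. Then $\Confdim(\partial\Gamma)\le p$.
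\end{lemma}
\begin{proof}
Let $B=\{g:|g|\le n+\delta\}$ and set $\kappa(0)=0$. We claim that
\begin{equation}\label{eq-recursion}
\kappa(N)\le\#B+\sum_{g\in A_n}\kappa(\lfloor\omega(g)N\rfloor)\qquad\text{for all }N\geq 1.
\end{equation}
Since $\omega<1$, induction on $N$ then gives $\kappa(N)\le\frac{\#B}{1-\theta}N^p$, and Theorem \ref{thm-count} concludes the proof.

Take a detour with vertices $x_0,\ldots,x_k$, where $k\le N$, that avoids $B$. Then $|x_i|>n$, and $(x_{i-1},x_i)>n$ by (H2). Put $i_0=0$, and let $i_j$ be the first index $i>i_{j-1}$ with $(x_{i_{j-1}},x_i)\le n$, as long as there is one. This defines $i_0<\cdots<i_m$, and $m\ge1$ because $(x_0,x_k)=0$. Write $y_j=x_{i_j}$. By (H1) and the choice of the indices,
$$n-\delta<(y_{j-1},y_j)\le n\quad\text{for }1\le j\le m,\qquad (y_m,x_k)>n.$$
Let $g_j$ be a point closest to $1$ on a geodesic $[y_{j-1},y_j]$. Then $g_j\in A_n$ by (H2), and its products with $y_{j-1}$ and $y_j$ exceed $n-\delta$ by \eqref{eq-on-geodesic}. So $(g_j,g_{j+1})>n-2\delta$, whence $d(g_j,g_{j+1})\le6\delta$. Moreover $(x_0,g_1)$ and $(g_m,x_k)$ exceed $n-2\delta>2\delta$, while
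$$0=(x_0,x_k)\ge\min\{(x_0,g_1),(g_1,g_m),(g_m,x_k)\}-2\delta.$$
Thus $g_1,\ldots,g_m$ is a crossing. It follows that
$$\sum_j(i_j-i_{j-1})\le N\le\sum_j\omega(g_j)N,$$
so $i_j-i_{j-1}\le\lfloor\omega(g_j)N\rfloor$ for some $j$. The part of the detour between $y_{j-1}$ and $y_j$, translated by $g_j^{-1}$, is a detour with at most that many sides. Therefore, if $S_M$ denotes an $M$-barrier of least cardinality and $S_0=\emptyset$, the set $B\cup\bigcup_{g\in A_n}gS_{\lfloor\omega(g)N\rfloor}$ is an $N$-barrier. This proves \eqref{eq-recursion}.
\end{proof}

\subsection{Regular maps do not collapse crossings}
Let $X'$ be a locally finite Cayley graph of $\Gamma'$ satisfying $\mathrm C(a,V)$, with distance $d'$ and hyperbolicity constant $\delta'$. Let $f\colon\Gamma\to\Gamma'$ be $\lambda$-Lipschitz, with fibres of cardinality at most $\lambda$ and with $f(1)=1$. Gromov products of points of $\Gamma'$ are taken in $X'$.

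\begin{prop}\label{prop-noncollapse}
There are $M,n_0$ such that for $n\ge n_0$ every crossing $g_1,\ldots,g_m$ of $A_n$ contains a point $g_i$, $i\geq 2$, with $(f(g_1),f(g_i))_1\le M$.
\end{prop}
\begin{proof}
The constants below depend neither on $n$ nor on the crossing. We assume $n>6\delta$. Let $\sigma$ be a geodesic of $X'$ from $1$ to $f(g_1)$. We look for a geodesic from $1$ to a point of the crossing whose image moves away from $\sigma$ at linear speed.\vspace{1mm}

\noindent\textbf{Step 1.} \emph{Few points are sent close to $\sigma$.}\\
Choose $\beta\in(0,1]$ so small that, for all $k$, balls of radius $\beta k$ in $X'$ have at most $e^{a_0k/2}$ vertices. Call $y\in\Gamma$ \emph{bad} if $d'(f(y),\sigma)\le\beta|y|$. If $y$ is bad and $|y|=k$, then $d'(1,f(y))\le\lambda k$, so $f(y)$ is within $\beta k$ of one of the first $(\lambda+1)k+1$ vertices of $\sigma$. Hence there are at most $Cke^{a_0k/2}$ bad elements of length $k\geq 1$.\vspace{1mm}

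\noindent\textbf{Step 2.} \emph{If $k_0$ is large enough, there are $i\geq 2$ and a geodesic $[1,g_i]$ containing no bad element of length at least $k_0$.}\\
Put $\psi(y)=\rho_0(\zeta(g_1),\zeta(y))$. We have $\psi(g_1)=0$, and $\psi(g_m)\ge c_0$ by \eqref{eq-far}. By \eqref{eq-near}, $|\psi(g_i)-\psi(g_{i+1})|\le Ce^{-a_0n}$. For $t\in(0,c_0]$ let $g^t$ be the first point of the crossing with $\psi(g^t)\ge t$. Then $g^t\ne g_1$ and $|\psi(g^t)-t|\le Ce^{-a_0n}$.

If $y\in[1,g^t]$, then $(y,g^t)=|y|\le n+\delta$, so \eqref{eq-near} gives $|\psi(y)-t|\le Ce^{-a_0|y|}$. Thus each $y$ can lie on $[1,g^t]$ only for $t$ in an interval of length $2Ce^{-a_0|y|}$. By Step 1, the intervals of the bad elements of length at least $k_0$ have total length at most $C\sum_{k\ge k_0}ke^{-a_0k/2}$. This is less than $c_0$ for large $k_0$, so some $t$ avoids all of them.\vspace{1mm}

\noindent\textbf{Step 3.} \emph{Conclusion.}\\
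Fix $k_0$ as in Step 2 and so large that $V\sum_{k\ge k_0}e^{-a(\beta k-\lambda)}<e^{-2a\delta'}$. Assume $n>k_0+\delta$. Let $y_0,\ldots,y_l=g_i$ be the geodesic of Step 2, so that $l>k_0$, and put $z_k=f(y_k)$. For every vertex $o$ of $\sigma$ and all $k_0\le k<l$ we have
$$(z_k,z_{k+1})_o\ge d'(o,z_k)-\lambda\ge\beta k-\lambda.$$
The chain condition gives $(z_{k_0},z_l)_o>2\delta'$.

Fix an integer $r>\lambda k_0+2\delta'$ and put $M=2r$. Suppose that $(f(g_1),z_l)_1>M$. Then $\sigma$ has a vertex $o$ at distance $r$ from $1$. It satisfies
$$(1,z_{k_0})_o\ge r-\lambda k_0>2\delta',\qquad (z_l,f(g_1))_o\ge M-r>2\delta'.$$
Hyperbolicity, applied to the chain $1,z_{k_0},z_l,f(g_1)$, yields $(1,f(g_1))_o>0$. This is impossible because $o\in\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-monotone}]
Let $f\colon\Gamma\to\Gamma'$ be regular. After a translation we may assume $f(1)=1$. Let $p>\Confdim(\partial\Gamma')$. By Corollary \ref{cor-cayley} we can choose $X'$ as above with $h_{X'}<ap$. For $n\geq n_0$ and every crossing $g_1,\ldots,g_m$ of $A_n$, Proposition \ref{prop-noncollapse} and the chain condition give
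$$e^{-aM}\le V\sum_{i=1}^{m-1}e^{-a(f(g_i),f(g_{i+1}))_1}\le Ve^{6a\lambda\delta}\sum_{i=1}^{m}e^{-a\,d'(1,f(g_i))}.$$
So the weight $\omega(g)=Ve^{a(M+6\lambda\delta)}e^{-a\,d'(1,f(g))}$ has sum at least $1$ on each of these crossings. On the other hand
$$\sum_{g\in\Gamma}\omega(g)^p\le C\lambda\sum_{g'\in\Gamma'}e^{-ap\,d'(1,g')}<+\infty.$$
Hence $\sum_{g\in A_n}\omega(g)^p<1$ for large $n$. By Lemma \ref{lem-weights}, $\Confdim(\partial\Gamma)\le p$.
\end{proof}

\section{An example}
After rescaling, the graphs of Corollary \ref{cor-cayley} satisfy $\mathrm C(1,V)$ and have critical exponent close to the conformal dimension. We show that in general $V$ cannot be kept bounded.

Let $\Delta=\langle\alpha,\beta\mid\alpha^5=\beta^5=(\alpha\beta)^5=1\rangle$, acting cocompactly on the Poincar\'e disc $\mathbb H^2$. It has no involutions, so the stabilizer of the axis of a hyperbolic element is infinite cyclic. Choose such an axis $\mathcal A$ whose translates cut $\mathbb H^2$ into bounded pieces. For instance, lift a filling closed geodesic of a closed surface covering $\Delta\backslash\mathbb H^2$. Let $\langle\gamma\rangle$ be the stabilizer of $\mathcal A$, let $\Delta'$ be a second copy of $\Delta$, and set
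$$\Gamma=\Delta*_{\langle\gamma\rangle}\Delta'.$$

\begin{lemma}\label{lem-example}
The group $\Gamma$ acts geometrically on a proper \textup{CAT}$(-1)$ space, and $\Confdim(\partial\Gamma)=1$.
\end{lemma}
\begin{proof}
Take a copy of $\mathbb H^2$ for each vertex of the Bass-Serre tree, and glue adjacent copies equivariantly along the translates of $\mathcal A$. The result is CAT$(-1)$ by repeated use of \cite{BH99}, Theorem II.11.1. The points of $\mathcal A$ lying on other translates form a discrete set. We compose the gluing map with a translation of $\mathcal A$ that moves this set off itself. Then every point lies in finitely many planes. We obtain a locally finite polygonal complex with finitely many orbits of cells and finite stabilizers, which proves the first claim.

By \cite{CM22}, Theorem 1.1, if a hyperbolic group is not virtually free and splits over elementary subgroups, then its conformal dimension is the maximum of $1$ and the conformal dimensions of the infinite vertex groups. Here the vertex groups are cocompact Fuchsian, so this maximum is $1$.
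\end{proof}

Theorem \ref{thm-gap} follows from Lemma \ref{lem-example} and the case $V=1$ of the next result.

\begin{theo}\label{theo-gap}
For every $V\ge1$ there is $\varepsilon>0$ such that every proper isometric action of $\Gamma$ on a geodesic space satisfying $\mathrm C(1,V)$ has critical exponent at least $1+\varepsilon$.
\end{theo}

We use four facts about isometric actions on a geodesic $\delta$-hyperbolic space. We write $\ell(g)=\lim_n d(o,g^no)/n$, and $L(F)=\inf_x\max_{g\in F}d(x,gx)$ for a finite set $F$ of isometries.
\begin{itemize}
\item[(F1)] $L(F)\le\max\{\ell(g):g\in F\cup F^2\}+C_\delta$, with $C_\delta$ depending only on $\delta$ (\cite{BF21}, Theorem 1.4).
\item[(F2)] $d(o,g^2o)\le d(o,go)+\ell(g)+2\delta$. This does not require the space to be geodesic \cite{Ore18}.
\item[(F3)] If $\ell(g)\ge c$ and $d(o,go)\le C$, then $n\mapsto g^no$ is a quasigeodesic with constants depending only on $c$ and $C$. By the Morse lemma, $(g^{-m}o,g^no)_o$ is bounded for $m,n\ge0$, and so is the Hausdorff distance between two such orbits of $g$. The bounds depend only on $c,C,\delta$.
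\item[(F4)] If $T$ freely generates a free subsemigroup and $s$ exceeds the critical exponent, then $\sum_{g\in T}e^{-sd(o,go)}\le1$. Indeed, the sum of all powers of this number is at most the Poincar\'e series $\sum_g e^{-sd(o,go)}$, which converges.
\end{itemize}
As in \cite{Cav21}, the proof passes to the limit along a sequence of actions by means of a uniform counting estimate. Its last step is the free product argument of \cite{DOP00}.

\begin{proof}[Proof of Theorem \ref{theo-gap}]
Suppose that there are such actions on spaces $(X_j,d_j)$ with critical exponents less than $s_j:=1+1/j$. All the $X_j$ are $\delta$-hyperbolic for $\delta=\log2V$. We write $\ell_j,L_j$ for the quantities $\ell,L$ in $X_j$. Constants do not depend on $j$.\vspace{1mm}

\noindent\textbf{Step 1.} \emph{A limit pseudometric on $\Delta$.}\\
For $F=\{\alpha,\beta\}$ all elements of $F\cup F^2$ have finite order. By (F1) there is a point $o_j\in X_j$ moved at most $C$ by $\alpha$ and $\beta$. In the same way there is a point $o_j'$ moved at most $C$ by the generators of $\Delta'$. Put $\|g\|_j=d_j(o_j,go_j)$. After passing to a subsequence, $\|g\|_j$ converges to a number $\|g\|$ for each $g\in\Delta$. The left-invariant pseudometric $\|g^{-1}g'\|$ satisfies $\mathrm C(1,V)$. We denote its Gromov product at the identity by $(g,g')_\infty$.

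Let $B_r$ be the word ball of radius $r$ in $\Delta$, so that $\#B_r\ge e^{vr}$ for some $v>0$. Counting the elements of $B_r^k=B_{rk}$ and using $h_{X_j}\le2$, we get $L_j(B_r)\ge vr/2$. Fix $r$ with $vr/2\geq C_\delta+1$. By (F1), along a further subsequence there is a fixed $u\in B_{2r}$ with $\ell_j(u)\ge1$ for all $j$. By (F3),
\begin{equation}\label{eq-u}
(u^{-m},u^n)_\infty\le C\qquad\text{for all }m,n\ge0.
\end{equation}

From now on $|g|=d_{\mathbb H^2}(0,g0)$, and $g^\pm\in\partial\mathbb H^2$ are the fixed points of an element $g\in\Delta$ of infinite order. We fix $D\ge1$ such that the orbit $\Delta0$ is $D$-dense, and put $R_n=\{g\in\Delta: n-D\le|g|\le n+D\}$.\vspace{1mm}

\noindent\textbf{Step 2.} \emph{For all $n\geq 1$ we have $c\le\sum_{g\in R_n}e^{-\|g\|}\le C$.}\\
For any two points $x,y$ of the closed disc there is $b\in\Delta$ with $by\ne x$. By compactness, there is a finite set $F\subset\Delta$ such that for all $g,g'\in\Delta$ we can choose $b\in F$ with $|gbg'|\ge|g|+|g'|-C$. If $g'\in R_n$ and $x=gbg'$, then $g0$ is at bounded distance from $[0,x0]$, and its distance from $x0$ differs from $n$ by a bounded amount. So the map $(g,g')\mapsto gbg'$ on $\Delta\times R_n$ has fibres of cardinality bounded independently of $n$. With $P_j=\sum_{g\in\Delta}e^{-s_j\|g\|_j}<+\infty$, the triangle inequality gives
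$$P_j\cdot\sum_{g'\in R_n}e^{-s_j\|g'\|_j}\le C\cdot P_j.$$
Dividing by $P_j$ and letting $j\to+\infty$ proves the upper bound.

For $\xi\in\partial\mathbb H^2$ let $\xi(n)$ be the point of the ray $[0,\xi)$ at distance $n$ from $0$. Choose $g_n(\xi)\in R_n$ sending $0$ within distance $D$ of $\xi(n)$, and put
$$q_n(\xi,\xi')=e^{-(g_n(\xi),\,g_n(\xi'))_\infty}.$$
For a closed arc $I$ with endpoints $\xi,\xi'$, let $R_n(I)\subseteq R_n$ consist of the elements sending $0$ within distance $D$ of $\{z(n):z\in I\}$. Following this curve and erasing loops, we join $g_n(\xi)$ to $g_n(\xi')$ by distinct elements of $R_n(I)$ such that $|g^{-1}g'|\le2D+1$ for consecutive elements $g,g'$. For such a pair $(g,g')_\infty\ge\|g\|-C$. The chain condition gives
\begin{equation}\label{eq-arc}
q_n(\xi,\xi')\le C\sum_{g\in R_n(I)}e^{-\|g\|}.
\end{equation}
The elements $g_n(u^\pm)$ have the form $u^{\pm m}b$ with $m\ge0$ and $b$ in a finite set. So $q_n(u^-,u^+)\ge c$ by \eqref{eq-u}, and \eqref{eq-arc} proves the lower bound.\vspace{1mm}

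\noindent\textbf{Step 3.} \emph{Let $E<\Delta$ be the stabilizer of the axis $\mathcal B$ of a hyperbolic element. Then the sums $\sum_{g\in T}e^{-\|g\|}$ are unbounded as $T$ ranges over the finite subsets of $\Delta$ meeting each coset $gE$ at most once.}\\
Choose $b\in\Delta$ such that $\mathcal B$ and $b\mathcal B$ have no common endpoint. If $J\subset\mathcal B$ is a large enough compact segment, every point of $\mathbb H^2$ has its projection to $\mathcal B$ in $J$ or its projection to $b\mathcal B$ in $bJ$. Let $\Omega$ be the set of $g\in\Delta$ such that the projection of $g^{-1}0$ to $\mathcal B$ lies in $J$. For every $g\in\Delta$, either $g\in\Omega$ or $gb\in\Omega$. Since $\sum_{g\in\Delta}e^{-\|g\|}=+\infty$ by Step 2, the sum over $\Omega$ diverges too. Finally, $\Omega$ meets each coset $gE$ in a bounded number of elements.\vspace{1mm}

\noindent\textbf{Step 4.} \emph{We have $\lim_m\|\gamma^m\|/m>0$.}\\
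Suppose that the limit is $0$. Choose $k\geq 1$ and $t\in\Delta$ such that $\gamma^k$ and $t$ generate a free group of rank two. By (F4) and a passage to the limit, $\sum_{m\ge1}e^{-\|\gamma^{km}t\|}\le1$. Hence $\|\gamma^m\|\to+\infty$. By (F2), applied to the limit pseudometric,
$$(\gamma^{-m},\gamma^m)_\infty=\|\gamma^m\|-\tfrac12\|\gamma^{2m}\|\ge\tfrac12\|\gamma^m\|-\delta\longrightarrow+\infty.$$
For fixed $g\in\Delta$ we can write $g_n(g\gamma^\pm)=g\gamma^{\pm m}b_\pm$, where $m=m(n)\to+\infty$ and $b_\pm$ stay in a finite set. Therefore
\begin{equation}\label{eq-shortcut}
\lim_{n\to+\infty}q_n(g\gamma^-,g\gamma^+)=0\qquad\text{for all }g\in\Delta.
\end{equation}

By Step 2, the measures $\frac1M\sum_{|g|\le M}e^{-\|g\|}\,\mathrm{Dirac}_{g0}$ have bounded mass. Along a sequence $M_i\to+\infty$ they converge weakly to a finite measure $\mu$ on the closed disc. We have $e^{-\|gg'\|}\ge e^{-\|g\|}e^{-\|g'\|}$, and for fixed $g$ the terms with $M<|gg'|\le M+|g|$ have total mass $O(1/M)$. Hence $\mu\ge e^{-\|g\|}g_*\mu$. In particular $\mu(\{g\xi\})\ge e^{-\|g\|}\mu(\{\xi\})$ for every $\xi\in\partial\mathbb H^2$. The stabilizer of $\xi$ is contained in a group $E$ as in Step 3. Since $\mu$ is finite, it has no atoms on $\partial\mathbb H^2$.

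Put $q=\limsup_i\frac1{M_i}\sum_{n\le M_i}q_n$. This function has the following properties:
\begin{itemize}
\item[(a)] $q(\xi_0,\xi_k)\le V\sum_{i=1}^k q(\xi_{i-1},\xi_i)$, by the chain condition;
\item[(b)] $q(\xi,\xi')\le C\mu(I)$ for every closed arc $I$ with endpoints $\xi,\xi'$, by \eqref{eq-arc}, since $R_n(I)0$ eventually lies in any given closed neighbourhood of $I$;
\item[(c)] $q(g\gamma^-,g\gamma^+)=0$ for all $g\in\Delta$, by \eqref{eq-shortcut};
\item[(d)] $q(u^-,u^+)>0$.
\end{itemize}
Call an open arc a \emph{shortcut} if its endpoints are those of a translate of $\mathcal A$. A geodesic ray contained in no translate of $\mathcal A$ crosses infinitely many translates, and these leave every compact set. So every point of the circle lies in arbitrarily small shortcuts.

Let $I$ be an open arc from $u^-$ to $u^+$ and let $U\subseteq I$ be open. Take a compact subset of $U$ of measure at least $\frac23\mu(U)$, and a minimal finite cover of it by shortcuts contained in $U$. A minimal cover by intervals is the union of two families of pairwise disjoint intervals. One of these families has measure at least $\frac13\mu(U)$. Start with $U=I$, remove the closures of the chosen shortcuts, and repeat. As $\mu$ has no atoms, for every $\tau>0$ we obtain finitely many disjoint shortcuts whose complement in $\overline I$ has measure less than $\tau$. Applying (a), (b) and (c) to the chain formed by their endpoints gives $q(u^-,u^+)\le VC\tau$. This contradicts (d).\vspace{1mm}

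\noindent\textbf{Step 5.} \emph{Conclusion.}\\
By Step 4 there is $m$ with $\|\gamma^{2m}\|>\|\gamma^m\|+2\delta+1$. By (F2), $\ell_j(\gamma)\ge1/m$ for large $j$. The element $\gamma$ lies in both $\Delta$ and $\Delta'$, so it moves both $o_j$ and $o'_j$ a bounded amount. By (F3) there are integers $n_j$ with $d_j(o_j,\gamma^{n_j}o_j')\le C$. Fix $t'\in\Delta'\setminus\langle\gamma\rangle$ and put $t_j=\gamma^{n_j}t'\gamma^{-n_j}$. Then $t_j\in\Delta'\setminus\langle\gamma\rangle$ and $\|t_j\|_j\le C$.

Let $T\subset\Delta\setminus\langle\gamma\rangle$ be a finite set meeting each coset $g\langle\gamma\rangle$ at most once. A product $g_1t_j\cdots g_kt_j$ with $g_i\in T$ is a reduced word of the amalgam. Its value determines $k$ and $g_1\langle\gamma\rangle$, hence $g_1$, and inductively all the $g_i$. So $Tt_j$ freely generates a free semigroup, and (F4) gives
$$\sum_{g\in T}e^{-s_j(\|g\|_j+C)}\le1.$$
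Letting $j\to+\infty$ we get $\sum_{g\in T}e^{-\|g\|}\le e^C$ for every such $T$. This contradicts Step 3.
\end{proof}

\begin{thebibliography}{HMT22}

\bibitem[BF06]{BF06}
M.~Bonk and T.~Foertsch.
\newblock Asymptotic upper curvature bounds in coarse geometry.
\newblock {\em Math. Z.}, 253:753--785, 2006.

\bibitem[BF21]{BF21}
E.~Breuillard and K.~Fujiwara.
\newblock On the joint spectral radius for isometries of non-positively curved spaces and uniform growth.
\newblock {\em Ann. Inst. Fourier}, 71:317--391, 2021.

\bibitem[BH99]{BH99}
M.~Bridson and A.~Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer, 1999.

\bibitem[BK05]{BK05}
M.~Bonk and B.~Kleiner.
\newblock Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary.
\newblock {\em Geom. Topol.}, 9:219--246, 2005.

\bibitem[BK13]{BK13}
M.~Bourdon and B.~Kleiner.
\newblock Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups.
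\newblock {\em Groups Geom. Dyn.}, 7:39--107, 2013.

\bibitem[Bou97]{Bou97}
M.~Bourdon.
\newblock Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow.
\newblock {\em Geom. Funct. Anal.}, 7:245--268, 1997.

\bibitem[BST12]{BST12}
I.~Benjamini, O.~Schramm, and \'A.~Tim\'ar.
\newblock On the separation profile of infinite graphs.
\newblock {\em Groups Geom. Dyn.}, 6:639--658, 2012.

\bibitem[Buy05]{Buy05}
S.~Buyalo.
\newblock Volume entropy of hyperbolic graph surfaces.
\newblock {\em Ergodic Theory Dynam. Systems}, 25:403--417, 2005.

\bibitem[Car13]{Car13}
M.~Carrasco~Piaggio.
\newblock On the conformal gauge of a compact metric space.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 46:495--548, 2013.

\bibitem[Cav21]{Cav21}
N.~Cavallucci.
\newblock Continuity of critical exponent of quasiconvex-cocompact groups under Gromov-Hausdorff convergence.
\newblock arXiv preprint, 2021.

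\bibitem[CM22]{CM22}
M.~Carrasco and J.~M. Mackay.
\newblock Conformal dimension of hyperbolic groups that split over elementary subgroups.
\newblock {\em Invent. Math.}, 227:795--854, 2022.

\bibitem[Coo93]{Coo93}
M.~Coornaert.
\newblock Mesures de Patterson-Sullivan sur le bord d'un espace hyperbolique au sens de Gromov.
\newblock {\em Pacific J. Math.}, 159:241--270, 1993.

\bibitem[DOP00]{DOP00}
F.~Dal'Bo, J.-P. Otal, and M.~Peign\'e.
\newblock S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis.
\newblock {\em Israel J. Math.}, 118:109--124, 2000.

\bibitem[HM25]{HM25}
D.~Hume and J.~M. Mackay.
\newblock Connecting conformal dimension and Poincar\'e profiles.
\newblock arXiv preprint, 2025.

\bibitem[HMT20]{HMT20}
D.~Hume, J.~M. Mackay, and R.~Tessera.
\newblock Poincar\'e profiles of groups.
\newblock {\em Rev. Mat. Iberoam.}, 36:1835--1886, 2020.

\bibitem[HMT22]{HMT22}
D.~Hume, J.~M. Mackay, and R.~Tessera.
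\newblock Poincar\'e profiles of Lie groups and a coarse geometric dichotomy.
\newblock {\em Geom. Funct. Anal.}, 32:1063--1133, 2022.

\bibitem[Kap07]{Kap07}
M.~Kapovich.
\newblock Problems on boundaries of groups and Kleinian groups.
\newblock Problem list, 2007.

\bibitem[MT10]{MT10}
J.~M. Mackay and J.~T. Tyson.
\newblock {\em Conformal dimension: theory and application}.
\newblock American Mathematical Society, 2010.

\bibitem[N\v S16]{NS16}
B.~Nica and J.~\v{S}pakula.
\newblock Strong hyperbolicity.
\newblock {\em Groups Geom. Dyn.}, 10:951--964, 2016.

\bibitem[Ore18]{Ore18}
E.~Oreg\'on-Reyes.
\newblock Properties of sets of isometries of Gromov hyperbolic spaces.
\newblock {\em Groups Geom. Dyn.}, 12:889--910, 2018.

\bibitem[Pan89]{Pan89}
P.~Pansu.
\newblock Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative.
\newblock {\em Ann. Acad. Sci. Fenn. Ser. A I Math.}, 14:177--212, 1989.

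\bibitem[Pan21]{Pan21}
P.~Pansu.
\newblock Large scale conformal maps.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 54:831--887, 2021.

\end{thebibliography}

\end{document}
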